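\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Lipschitz estimates with arbitrary frequencies]{Uniform Lipschitz estimates in quasi-periodic and multiscale homogenization with arbitrary frequencies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Lipschitz estimates, up to the boundary and for both Dirichlet and Neumann conditions, for elliptic systems
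\[
-\dv\big(\cA(x,Mx)\nabla u\big)=F,
\]
where $\cA$ is Dini continuous and periodic in its second variable. The constants do not depend on the frequency matrix $M$. Hence the uniform Lipschitz estimate holds in multiscale homogenization without any separation of scales, which answers a question of Niu and Zhuge. It also holds in quasi-periodic homogenization without any Diophantine condition.

These results follow from a criterion valid for every bounded measurable elliptic coefficient field. For almost periodic coefficients, the criterion applies when the metric entropy of the set of translates is integrable. It also replaces the logarithmic condition of Armstrong and Shen by a Dini condition. We show that both conditions are sharp.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$, $m\ge1$ and $0<\mu\le1$. Write $\cE(\mu)$ for the set of linear maps $E$ of $\R^{m\times d}$ such that
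\[
\xi\cdot E\xi\ge\mu|\xi|^2\quad\text{and}\quad |E\xi|\le\mu^{-1}|\xi|\qquad\text{for all }\xi\in\R^{m\times d}.
\]
A \emph{coefficient field} is a measurable map $A:\R^d\to\cE(\mu)$. No symmetry is assumed. We study $\R^m$-valued weak solutions of $-\dv(A\nabla u)=F$ when
\begin{equation}\label{form}
A(x)=\cA(x,Mx).
\end{equation}
Here $M$ is a real $N\times d$ matrix, and the \emph{profile} $\cA:\R^d\times\R^N\to\cE(\mu)$ is $\Z^N$-periodic in its second variable. This form includes the quasi-periodic fields $\cA(Mx)$ and the multiscale fields $\cA(x,x/\e_1,\dots,x/\e_n)$.

The classical estimates for continuous coefficients deteriorate as $M$ grows. One therefore asks for bounds, independent of $M$, on
\begin{enumerate}
\item the H\"older norms of $u$ of every order less than one,
\item the $L^p$ norms of $\nabla u$ for $p<\infty$,
\item the $L^\infty$ norm of $\nabla u$.
\end{enumerate}
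The third bound is the best that can hold, because $\nabla u$ oscillates with the coefficients. For a single periodic scale it is due to Avellaneda and Lin \cite{AL}. For arbitrary scales $\e_1,\dots,\e_n$, Niu and Zhuge proved the first bound in \cite{NZ1} and the second in \cite{NZ2}, and they left the third open. The aim of this paper is to prove it.

\subsection{The problem and the main results}

Let $0<\alpha<1$ and $s>d$, and let $\Omega\subset\R^d$ be a bounded $C^{1,\alpha}$ domain with outer normal $\nu$. For weak solutions $u\in H^1(\Omega;\R^m)$ of $-\dv(A\nabla u)=F$ in $\Omega$, we consider the estimates
\begin{align}
\|\nabla u\|_{L^\infty(\Omega)}&\le C\big(\|F\|_{L^s(\Omega)}+\|f\|_{C^{1,\alpha}(\partial\Omega)}\big)&&\text{if $u=f$ on $\partial\Omega$},\label{dir}\\
\|\nabla u\|_{L^\infty(\Omega)}&\le C\big(\|F\|_{L^s(\Omega)}+\|g\|_{C^{\alpha}(\partial\Omega)}\big)&&\text{if $(A\nabla u)\nu=g$ on $\partial\Omega$}.\label{neu}
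\end{align}

\medskip
\noindent\textbf{Problem 1:} {\it For fields of the form \eqref{form}, do \eqref{dir} and \eqref{neu} hold with a constant independent of $M$?}
\medskip

\begin{definition}[Dini profile]
A profile $\cA$ is a \emph{Dini profile} if there is a non-decreasing function $\omega$ with
\[
[\omega]:=\sum_{l\ge0}\omega(2^{-l})<\infty
\]
such that $|\cA(x,\theta)-\cA(x',\theta')|\le\omega(t)$ whenever $|x-x'|_\infty\le t$ and $|\theta-\theta'|_\infty\le t$.
\end{definition}

Every H\"older continuous profile is a Dini profile. Our first theorem answers Problem 1.

\begin{thm}\label{main}
Let $\cA$ be a Dini profile, let $M$ be any real $N\times d$ matrix, and let $A$ be given by \eqref{form}. Then \eqref{dir} and \eqref{neu} hold with a constant depending only on $d$, $m$, $\mu$, $\alpha$, $s$, $\Omega$, $N$ and $[\omega]$.
\end{thm}

\begin{rem}
The Dini condition cannot be replaced by continuity, even when $M=0$; see \cite{JMV}.
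\end{rem}

The proof uses little of the form \eqref{form}, and this suggests a second question.

\medskip
\noindent\textbf{Problem 2:} {\it Which almost periodic fields satisfy a Lipschitz estimate at all scales?}
\medskip

For a coefficient field $A$ and $y\in\R^d$, put
\[
|y|_A:=\|A(\cdot+y)-A\|_{L^\infty(\R^d)}.
\]
Let $\cN_A(t)$ be the supremum of the cardinalities of the sets $Y\subset\R^d$ such that $|y-y'|_A>t$ for all distinct $y,y'\in Y$. A continuous field is uniformly almost periodic if and only if $\cN_A(t)<\infty$ for all $t>0$. We also use the moduli of continuity and of almost periodicity,
\[
\omega_A(t):=\sup_{|y|\le t}|y|_A,\qquad \rho_A(t):=\sup_{y\in\R^d}\inf_{|z|\le t}|y-z|_A .
\]

\begin{thm}\label{ap}
Let $A$ be a coefficient field satisfying one of the conditions
\[
{\rm(i)}\quad\int_0^\infty\log\cN_A(t)\,dt<\infty,\qquad\qquad
{\rm(ii)}\quad\int_0^1\frac{\omega_A(t)}{t}\,dt+\int_1^\infty\frac{\rho_A(t)}{t}\,dt<\infty .
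\]
Then \eqref{dir} and \eqref{neu} hold for the fields $A(\cdot/\e)$ with a constant independent of $\e>0$. Moreover, every solution of $\dv(A\nabla u)=0$ in a ball $B(x,R)$ satisfies
\begin{equation}\label{int}
\|\nabla u\|_{L^\infty(B(x,R/2))}\le C\Big(\fint_{B(x,R)}|\nabla u|^2\Big)^{1/2},
\end{equation}
where $C$ is independent of $u$, $x$ and $R$.
\end{thm}

Neither integrability condition can be weakened.

\begin{thm}\label{sharp}
Let $d\ge2$ and $m=1$. Let $\Theta:(0,1]\to[1,\infty)$ and $\varrho:[1,\infty)\to(0,1]$ be non-increasing, with $\int_0^1\Theta(t)\,dt=\infty$ and $\int_1^\infty\varrho(t)\,dt/t=\infty$. Consider either of the bounds
\[
{\rm(i)}\ \ \log\cN_A(Ct)\le C\big(\Theta(t)+\log\tfrac1t\big)\ \ (0<t\le1),\qquad
{\rm(ii)}\ \ \rho_A(t)\le C\varrho(t)\ \ (t\ge1).
\]
There are a symmetric, smooth, globally Lipschitz, uniformly elliptic and uniformly almost periodic field $A$ satisfying this bound for some $C$, and a solution of $\dv(A\nabla u)=0$ in $\R^d$, such that
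\[
u(x)=x_1\ \text{ in }B(0,1)\qquad\text{and}\qquad\liminf_{R\to\infty}\fint_{B(0,R)}|\nabla u|^2=0 .
\]
In particular, \eqref{int} fails for $A$.
\end{thm}

\subsection{Applications to multiscale and quasi-periodic operators}\label{applications}

The first application is the case left open in \cite{NZ1}.

\begin{cor}\label{multi}
Let $\cA(x,y_1,\dots,y_n)$ be a Dini profile, $\Z^d$-periodic in each $y_i$. Then \eqref{dir} and \eqref{neu} hold for
\[
A(x)=\cA\Big(x,\frac{x}{\e_1},\dots,\frac{x}{\e_n}\Big)
\]
with a constant independent of $(\e_1,\dots,\e_n)\in(0,\infty)^n$.
\end{cor}

The second covers all frequencies, including Liouville and resonant ones.

\begin{cor}\label{quasi}
Let $A(x)=\cA(Mx)$, where $\cA$ is a Dini profile with no slow variable. Then \eqref{int} holds with the constant $C\exp(CN[\omega])$, where $C=C(d,m,\mu)$. Every solution of $\dv(A\nabla u)=0$ in $\R^d$ with $u(x)=o(|x|)$ at infinity is constant.
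\end{cor}

\subsection{Relation to earlier work}

We compare our results with the closest ones known to us.

\subsubsection{Periodic and multiscale homogenization}
For one periodic scale, \eqref{dir} was proved in \cite{AL}. The estimate \eqref{neu} is due to Kenig, Lin and Shen \cite{KLS} for symmetric coefficients and to Armstrong and Shen \cite{AS} in general.

For several scales, Niu, Shen and Xu \cite{NSX} obtained Lipschitz estimates under a power-type separation condition on the $\e_i$. Niu, Xu and Zhuge \cite{NXZ} weakened the separation condition for analytic profiles. Without separation, Lipschitz estimates were known for laminates \cite{NZ1} and on restricted ranges of scales \cite{NZ2}. The method of \cite{NZ2} separates one scale from the others by Dirichlet's approximation theorem. We also use a pigeonhole argument, but its role is to count the scales at which homogenization is not effective (Theorem \ref{count}).

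\subsubsection{Almost periodic homogenization}
Quantitative results under a Diophantine condition go back to Kozlov \cite{Ko}; see also \cite{AGK,SZ}. Shen \cite{Sh15} introduced the modulus $\rho_A$ in this context and proved uniform H\"older estimates. Armstrong and Shen \cite{AS} proved Lipschitz estimates for H\"older continuous fields with $\rho_A(t)\le C(\log t)^{-\beta}$, where $\beta>5/2$ for the Dirichlet problem and $\beta>3$ for the Neumann problem.

Theorem \ref{ap} allows every $\beta>1$ for both problems, and Theorem \ref{sharp} excludes $\beta=1$. For Liouville frequencies $\rho_A$ can decay arbitrarily slowly, so Corollary \ref{quasi} does not follow from any condition on the rate of decay of $\rho_A$.

\subsubsection{Methods}
Proving Lipschitz bounds by comparison with constant coefficient problems at each scale is an idea of Avellaneda and Lin \cite{AL}, made quantitative by Armstrong and Smart \cite{ASm}. We use the approximate correctors of \cite{Sh15,SZ}, together with their stability under translations, and the div--curl argument of Murat and Tartar \cite{MT}. We sum the differences of successive comparison solutions as in Wang's proof of the Schauder estimates \cite{Wa}. The counterexample is built from radial stretchings like those of Meyers \cite{Me}.

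The new ingredients are a defect that refers to a single scale, an approximation error that is linear in these defects, and a bound for their sum in terms of entropy.

\subsection{Organization of the paper}
Section \ref{criterion} states the general criterion and the entropy bound. Section \ref{prelim} collects standard estimates. The results of Section \ref{criterion} are proved in Section \ref{proofcrit}, Theorems \ref{main} and \ref{ap} in Section \ref{proofmain}, and Theorem \ref{sharp} in Section \ref{proofsharp}. Section \ref{proofapp} derives the two corollaries.

\section{A general criterion}\label{criterion}

\begin{definition}[Defect]
The \emph{defect} of a coefficient field $A$ at scale $r>0$ is
\[
\delta_A(r):=\sup_{|y|\le2r}\ \inf_{|z|\le r}|y-z|_A .
\]
For $0\le r\le R\le\infty$, put
\[
\cD_A(r,R):=\sum_{j\in\Z:\ r\le2^j\le R}\delta_A(2^j).
\]
\end{definition}

Thus $\delta_A(r)$ is small when doubling the range of translations produces no essentially new translate of $A$. We have
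\begin{equation}\label{trivial}
\delta_A(r)\le\min\{\omega_A(r),\rho_A(r)\}\le2/\mu,
\end{equation}
where the bound by $\omega_A$ comes from the choice $z=y/2$.

An open set $\Omega\subset\R^d$ is called \emph{$C^{1,\alpha}$ at scale $R$} if the following holds for each $x_1\in\partial\Omega$. In some orthonormal coordinates with origin $x_1$, the set $\Omega$ coincides in $B(x_1,4R)$ with $\{x_d>\Gamma(x')\}$, where $\Gamma:\R^{d-1}\to\R$ satisfies
\[
\Gamma(0)=0,\qquad\|\nabla\Gamma\|_\infty\le\tfrac1{10},\qquad R^\alpha[\nabla\Gamma]_{C^\alpha}\le1 .
\]
A bounded $C^{1,\alpha}$ domain has this property for all small $R$, and $\R^d$ has it for all $R$. Given $x_0\in\overline\Omega$, we write
\[
\Omega_r:=\Omega\cap B(x_0,r),\qquad \|G\|_{\alpha,r}:=\|G\|_{L^\infty(\Omega_r)}+r^\alpha[G]_{C^\alpha(\Omega_r)} .
\]

\begin{definition}[Local solution]
A function $u\in H^1(\Omega_r;\R^m)$ \emph{solves $(A,f,G)$ in $\Omega_r$} if the identity
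\[
\int_{\Omega_r}(A\nabla u-G)\cdot\nabla v=0
\]
holds in one of the following senses.
\begin{itemize}
\item \emph{Dirichlet case:} it holds for all $v\in C_c^\infty(\Omega_r;\R^m)$, and $u=f$ on $\partial\Omega\cap B(x_0,r)$.
\item \emph{Neumann case:} it holds for all $v\in C_c^\infty(B(x_0,r);\R^m)$. Here we put $f=0$.
\end{itemize}
\end{definition}

One of the two cases is fixed throughout each statement and its proof.

\subsection{The gradient bound}

\begin{thm}\label{general}
Let $A$ be any coefficient field, let $\Omega$ be $C^{1,\alpha}$ at scale $R$, and let $x_0\in\overline\Omega$. If $u$ solves $(A,f,G)$ in $\Omega_R$, then for $0<r\le R$,
\[
\Big(\fint_{\Omega_r}|\nabla u|^2\Big)^{1/2}\le C\exp\big(C\cD_A(r,R)\big)\Big\{\Big(\fint_{\Omega_R}|\nabla u|^2\Big)^{1/2}+\|\nabla f\|_{\alpha,R}+\|G\|_{\alpha,R}\Big\},
\]
where $C=C(d,m,\mu,\alpha)$.
\end{thm}

\begin{rem}
By \eqref{trivial}, this contains the classical estimate for Dini continuous coefficients. It also contains the large-scale estimate for measurable $\Z^d$-periodic coefficients, since then $\delta_A(r)=0$ for $r\ge\sqrt d$.
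\end{rem}

\subsection{The entropy bound}

Let $\cN_A(t,R)$ be defined like $\cN_A(t)$, with $Y$ restricted to the closed ball of radius $R$ about the origin.

\begin{thm}\label{count}
For every coefficient field $A$ and all $t,R>0$,
\[
\#\{j\in\Z:\ 2^j\le R,\ \delta_A(2^j)>t\}\le2\log_2\cN_A(t,3R).
\]
Consequently,
\[
\cD_A(0,R)\le2\int_0^\infty\log_2\cN_A(t,3R)\,dt,\qquad
\cD_A(0,\infty)\le2\int_0^\infty\log_2\cN_A(t)\,dt .
\]
\end{thm}

\begin{rem}
For a field \eqref{form}, the positions of the scales with large defect depend on the arithmetic of $M$. Theorem \ref{general} does not require knowing these positions, and Theorem \ref{count} bounds their number independently of $M$.
\end{rem}

\section{Preliminaries}\label{prelim}

In Sections \ref{prelim} and \ref{proofcrit}, constants depend only on $d$, $m$, $\mu$ and $\alpha$. The set $\Omega$ is $C^{1,\alpha}$ at scale $R$, the point $x_0$ lies in $\overline\Omega$, and $0<r\le R$. Note that $|\Omega_r|\ge cr^d$.

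\subsection{Subdomains}\label{subdomains}

For each $r$ we choose a domain $U_r$ with
\begin{equation}\label{sandwich}
\Omega_{r/16}\subset U_r\subset\Omega_r .
\end{equation}
If $B(x_0,r/16)\subset\Omega$, let $U_r$ be this ball. Otherwise take $x_1\in\partial\Omega$ with $|x_1-x_0|<r/16$, and use the coordinates at $x_1$. Fix once and for all a smooth domain $W$ with
\[
B(0,\tfrac14)\cap\{x_d>0\}\subset W\subset B(0,\tfrac12)\cap\{x_d>0\},
\]
and put $U_r:=\{(x',x_d+\Gamma(x')):x\in rW\}$. Since $|\Gamma(x')|\le|x'|/10$, this set contains $\Omega\cap B(x_1,r/5)$ and lies in $\Omega\cap B(x_1,3r/5)$. This gives \eqref{sandwich}.

We call \emph{admissible} the domains $r^{-1}(U_r-x_0)$ and the balls $B(0,1)$ and $B(0,1/2)$. They lie in $B(0,1)$ and are uniformly $C^{1,\alpha}$. In particular, an admissible domain $U$ satisfies
\begin{equation}\label{layer}
|\{x\in U:\dist(x,\partial U)<t\}|\le Ct\qquad(t>0).
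\end{equation}
Let $V(U)$ be $H^1_0(U;\R^m)$ in the Dirichlet case, and the space of functions of mean zero in $H^1(U;\R^m)$ in the Neumann case.

\subsection{Meyers and Schauder estimates}

The next two lemmas are classical; see \cite{Me,Gi,Sh18} for the first and \cite{ADN,Gi,Sh18} for the second.

\begin{lem}\label{meyers}
There is $p=p(d,m,\mu)>2$ such that the following hold for every coefficient field $A$.
\begin{itemize}
\item[(1)] If $u$ solves $(A,f,G)$ in $\Omega_r$, then
\[
\Big(\fint_{\Omega_{r/2}}|\nabla u|^p\Big)^{1/p}\le C\Big\{\Big(\fint_{\Omega_r}|\nabla u|^2\Big)^{1/2}+\|\nabla f\|_{L^\infty(\Omega_r)}+\|G\|_{L^\infty(\Omega_r)}\Big\}.
\]
\item[(2)] If $\dv(A\nabla v)=0$ in a ball $B$ and $v(x)=\xi x$ on $\partial B$, then $(\fint_B|\nabla v|^p)^{1/p}\le C|\xi|$.
\end{itemize}
\end{lem}

\begin{lem}\label{schauder}
Let $E\in\cE(\mu^3)$ be constant.
\begin{itemize}
\item[(1)] If $u$ solves $(E,f,G)$ in $\Omega_r$, then
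\[
\|\nabla u\|_{\alpha,r/2}\le C\Big\{\Big(\fint_{\Omega_r}|\nabla u|^2\Big)^{1/2}+\|\nabla f\|_{\alpha,r}+\|G\|_{\alpha,r}\Big\}.
\]
\item[(2)] Let $U$ be admissible and $h\in L^\infty(U;\R^m)$. Let $z\in V(U)$ satisfy $\int_U\nabla z\cdot E\nabla v=\int_Uh\cdot v$ for all $v\in V(U)$. Then $\|\nabla z\|_{C^\alpha(U)}\le C\|h\|_{L^\infty(U)}$.
\end{itemize}
\end{lem}

\subsection{Two energy estimates}

We need Caccioppoli's inequality with an $L^1$ norm on the right.

\begin{lem}\label{cacc}
Let $A$ take values in $\cE(\mu^3)$. If $w$ solves $(A,0,G)$ in $\Omega_r$, then
\[
\Big(\fint_{\Omega_{r/2}}|\nabla w|^2\Big)^{1/2}\le\frac Cr\fint_{\Omega_r}|w|+C\|G\|_{L^\infty(\Omega_r)} .
\]
\end{lem}

\begin{proof}
By scaling we may take $r=1$. Fix $\sigma>2$ for which the Sobolev embedding $H^1\subset L^\sigma$ holds, and define $k>2$ by $\frac12=\frac1\sigma(1-\frac1k)+\frac1k$. Let $\vartheta\in C_c^\infty(B(x_0,1))$ satisfy $0\le\vartheta\le1$ and equal $1$ on $B(x_0,1/2)$. Testing the equation with $\vartheta^{2k}w$ gives
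\[
\|\vartheta^kw\|_{H^1(\Omega_1)}\le C\|\vartheta^{k-1}w\|_{L^2(\Omega_1)}+C\|G\|_{L^\infty(\Omega_1)} .
\]
By the H\"older and Sobolev inequalities, $\|\vartheta^{k-1}w\|_{L^2}\le C\|\vartheta^kw\|_{H^1}^{1-1/k}\|w\|_{L^1}^{1/k}$. The lemma follows from Young's inequality.
\end{proof}

For a function $F$ on $\R^d$, put
\[
\|F\|_S:=\sup_{x\in\R^d}\|F\|_{L^2(B(x,1))},\qquad\tau_yF:=F(\cdot+y).
\]
This norm is translation invariant, so $\|\kappa*F\|_S\le\|\kappa\|_{L^1}\|F\|_S$. The following lemma is also well known; see \cite{Sh15}.

\begin{lem}\label{massive}
Let $A$ be a coefficient field and $\|G\|_S<\infty$. The equation $v-\dv(A\nabla v)=\dv G$ in $\R^d$ has a unique solution with $\|v\|_S+\|\nabla v\|_S<\infty$, and
\[
\|v\|_S+\|\nabla v\|_S\le C\|G\|_S .
\]
\end{lem}

\begin{proof}
Let $v$ be a solution in this class. Test the equation with $e^{-c|x-y|}v(x)$, where $y\in\R^d$ and $c=c(\mu)$ is small. After absorbing the terms containing the gradient of the weight, we obtain
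\[
\int e^{-c|x-y|}\big(|v|^2+|\nabla v|^2\big)\,dx\le C\int e^{-c|x-y|}|G|^2\,dx\le C\|G\|_S^2 .
\]
This gives the bound and uniqueness. For existence, solve in $H^1(\R^d)$ with $G$ restricted to $B(0,n)$ and take a weak limit in $H^1_{\rm loc}$ as $n\to\infty$.
\end{proof}

\section{The proofs of Theorems \ref{general} and \ref{count}}\label{proofcrit}

\subsection{The main lemmas}

Write $\delta=\delta_A$. With $p$ from Lemma \ref{meyers}, put
\[
\frac1\sigma:=\frac12-\frac1p,\qquad\gamma:=\frac12\min\Big\{\alpha,\frac1\sigma\Big\},\qquad
\eta(r):=\sum_{j\ge0}2^{-\gamma j}\delta(2^{-j}r).
\]
For a function $\kappa$ on $\R^d$, let $\kappa_r:=r^{-d}\kappa(\cdot/r)$ and $\widehat\kappa(\zeta):=\int\kappa(x)e^{-2\pi ix\cdot\zeta}dx$.

The first lemma says that if a function inherits the almost periods of $A$, then $\delta(r)$ controls its oscillation at wavelength about $r$.

\begin{lem}\label{frequency}
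Let $\kappa$ be a Schwartz function with $\widehat\kappa$ supported in $\{|\zeta|\le1/6\}$. Suppose that $\|F\|_S<\infty$ and $\|\tau_yF-F\|_S\le|y|_A$ for all $y\in\R^d$. Then
\[
\|r\nabla\kappa_r*F\|_S\le C_\kappa\,\delta(r)\qquad\text{for all }r>0,
\]
where $C_\kappa$ depends only on $\kappa$ and $d$.
\end{lem}

\begin{proof}
Let $\delta'>\delta(r)$. For a unit vector $e$, apply the definition of $\delta(r)$ with $y=2re$. We obtain $w=y-z$ with
\[
w\cdot e\ge r,\qquad|w|\le3r,\qquad|w|_A<\delta' .
\]
Choose such vectors $w_1,\dots,w_d$ in turn, each time taking $e$ orthogonal to those already chosen. Then $|\det(w_1,\dots,w_d)|\ge r^d$. By Cramer's rule, every vector of length $r$ is a combination of the $w_i$ with coefficients bounded in terms of $d$. So it suffices to bound $(w\cdot\nabla\kappa_r)*F$ for $w\in\{w_1,\dots,w_d\}$.

Put $v=w/r$ and define $\kappa^v$ by
\[
\widehat{\kappa^v}(\zeta)=\frac{2\pi i\,v\cdot\zeta}{e^{2\pi i\,v\cdot\zeta}-1}\,\widehat\kappa(\zeta).
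\]
On the support of $\widehat\kappa$ we have $|v\cdot\zeta|\le1/2$. The quotient is therefore smooth there, with derivatives bounded uniformly in $|v|\le3$. Hence $\|\kappa^v\|_{L^1}\le C_\kappa$.

Since $\tau_v\kappa^v-\kappa^v=v\cdot\nabla\kappa$, we have
\[
(w\cdot\nabla\kappa_r)*F=(\kappa^v)_r*(\tau_wF-F).
\]
The right-hand side has norm at most $C_\kappa\delta'$. Now let $\delta'$ decrease to $\delta(r)$.
\end{proof}

We next define an effective matrix at each scale. For $\xi\in\R^{m\times d}$, let $v_{\xi,r}$ solve $\dv(A\nabla v)=0$ in $B(x_0,r)$ with boundary values $\xi x$. Put
\[
\overline A_r\xi:=\fint_{B(x_0,r)}A\nabla v_{\xi,r}.
\]
We have $\fint\nabla v_{\xi,r}=\xi$ and $\xi\cdot\overline A_r\xi=\fint\nabla v_{\xi,r}\cdot A\nabla v_{\xi,r}$. It follows that
\[
|\xi|\le\Big(\fint_{B(x_0,r)}|\nabla v_{\xi,r}|^2\Big)^{1/2}\le\mu^{-2}|\xi|,
\]
and so $\overline A_r\in\cE(\mu^3)$.

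\begin{lem}\label{flux}
Let $x_0=0$. Then $|\overline A_1-\overline A_{1/2}|\le C\eta(1)$. Moreover, let $U$ be admissible and let $u\in W^{1,p}(U;\R^m)$ satisfy $\dv(A\nabla u-G)=0$ in $U$. Then for every $\Psi\in C^\alpha(U;\R^{m\times d})$,
\begin{equation}\label{fluxest}
\Big|\int_U\Psi\cdot(A-\overline A_1)\nabla u\Big|\le C\eta(1)\big(\|\nabla u\|_{L^p(U)}+\|G\|_{C^\alpha(U)}\big)\|\Psi\|_{C^\alpha(U)} .
\end{equation}
\end{lem}

No boundary condition is imposed here on $u$ or on $\Psi$.

\begin{proof}
We first prove \eqref{fluxest} with another constant matrix $\widetilde A$, depending only on $A$, in place of $\overline A_1$.

\medskip
\noindent$\bullet$ \textit{Approximate correctors.}
Let $|\xi|=1$, and let $A^*$ be the adjoint of $A$. By Lemma \ref{massive} there is a unique $\chi$ such that
\[
\dv q=\chi,\qquad q:=A^*(\xi+\nabla\chi),\qquad\|\chi\|_S+\|\nabla\chi\|_S\le C .
\]
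The difference $v=\tau_y\chi-\chi$ satisfies
\[
v-\dv(A^*\nabla v)=\dv\big((\tau_yA^*-A^*)(\xi+\nabla\tau_y\chi)\big).
\]
A second application of Lemma \ref{massive} gives
\begin{equation}\label{inherit}
\|\tau_yF-F\|_S\le C|y|_A\qquad\text{for }F=\chi,\ \nabla\chi,\ q .
\end{equation}
So Lemma \ref{frequency} applies to these three functions, up to a constant factor.

\medskip
\noindent$\bullet$ \textit{Decomposition into frequencies.}
Fix a real radial Schwartz function $\varphi$ such that $\widehat\varphi$ equals $1$ near the origin and is supported in $\{|\zeta|\le1/6\}$. Since $\widehat\varphi(\zeta)-\widehat\varphi(2\zeta)$ vanishes near the origin, there is a Schwartz function $\kappa$, with $\widehat\kappa$ supported in the same ball, such that $\Delta\kappa=\varphi-\varphi_2$. For $\|F\|_S<\infty$ we then have
\begin{equation}\label{LP}
F=\varphi*F+\sum_{r=2^{-j},\ j\ge1}r^2\Delta\kappa_r*F\qquad\text{in }L^2(B(0,1)).
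\end{equation}

Define $\widetilde A$ by $\widetilde A^*\xi:=\fint_{B(0,1)}\varphi*q$, which is linear in $\xi$. Lemma \ref{frequency} bounds the gradients of $\varphi*\chi$ and $\varphi*q$. Together with Poincar\'e's inequality, this gives
\begin{equation}\label{low}
\|\varphi*\nabla\chi\|_{L^2(B(0,1))}+\|\varphi*q-\widetilde A^*\xi\|_{L^2(B(0,1))}\le C\delta(1).
\end{equation}

Now fix $r=2^{-j}$ with $j\ge1$. Let $q_1,\dots,q_d$ be the columns of $q$, and sum over repeated indices. Define the smooth $\R^m$-valued functions
\[
a:=r^2\partial_k\kappa_r*\partial_k\chi,\qquad
b_{ik}:=r^2(\partial_k\kappa_r*q_i-\partial_i\kappa_r*q_k),\qquad
c_i:=r^2\partial_i\kappa_r*\chi .
\]
Then $b_{ik}=-b_{ki}$. Since $\partial_kq_k=\chi$, we have
\begin{equation}\label{potentials}
r^2\Delta\kappa_r*\nabla\chi=\nabla a,\qquad r^2\Delta\kappa_r*q_i=\partial_kb_{ik}+c_i .
\end{equation}
Apply Lemma \ref{frequency} with $\kappa$ and with its first derivatives. By \eqref{inherit}, we get
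\begin{equation}\label{high}
\|a\|_S+\|b\|_S+\|c\|_S\le Cr\delta(r),\qquad\|\nabla a\|_S+\|\nabla b\|_S\le C\delta(r).
\end{equation}

\medskip
\noindent$\bullet$ \textit{Estimating each frequency.}
By linearity we may assume that $\|\nabla u\|_{L^p}+\|G\|_{C^\alpha}\le1$, and that $\Psi=\psi\xi$ with $|\xi|=1$ and a scalar function $\psi$ satisfying $\|\psi\|_{C^\alpha}\le1$. As $A^*\xi=q-A^*\nabla\chi$,
\[
\int_U\Psi\cdot(A-\widetilde A)\nabla u=\int_U\psi\,\nabla u\cdot(q-\widetilde A^*\xi)-\int_U\psi\,A\nabla u\cdot\nabla\chi .
\]
Insert \eqref{LP} for $q$ and $\nabla\chi$. By \eqref{low}, the low frequencies contribute at most $C\delta(1)$. By \eqref{potentials}, the scale $r$ contributes
\[
I_r=\int_U\psi\,\partial_iu\cdot\partial_kb_{ik}-\int_U\psi\,(A\nabla u-G)\cdot\nabla a-\int_U\psi G\cdot\nabla a+\int_U\psi\,\partial_iu\cdot c_i .
\]
The last integral is at most $Cr\delta(r)$ in absolute value.

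For the other three, put $t=\sqrt r$. Extend $\psi$ to a function in $C^\alpha(\R^d)$, mollify it at scale $t$, and multiply it on $U$ by $\min\{1,(t^{-1}\dist(x,\partial U)-1)_+\}$. The result $\psi'$ is Lipschitz and compactly supported in $U$. By \eqref{layer},
\[
\|\nabla\psi'\|_{L^\infty}\le C/t,\qquad\|\psi-\psi'\|_{L^\sigma(U)}\le C(t^\alpha+t^{1/\sigma})\le Cr^\gamma .
\]
Let $G'$ be obtained from $\psi G$ in the same way. Replace $\psi$ by $\psi'$ in the first two integrals, and $\psi G$ by $G'$ in the third. By H\"older's inequality and \eqref{high}, this changes $I_r$ by at most $Cr^\gamma\delta(r)$.

The new integrals can be integrated by parts:
\begin{align*}
\int_U\psi'\,\partial_iu\cdot\partial_kb_{ik}&=-\int_U\partial_k\psi'\,\partial_iu\cdot b_{ik},\\
\int_U\psi'\,(A\nabla u-G)\cdot\nabla a&=-\int_U(A\nabla u-G)\cdot(a\otimes\nabla\psi'),\\
\int_UG'\cdot\nabla a&=-\int_U(\dv G')\cdot a .
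\end{align*}
The first identity uses the antisymmetry of $b$, and the second uses the equation for $u$. By \eqref{high}, each right-hand side is bounded by $C(r/t)\delta(r)\le Cr^\gamma\delta(r)$. Hence $|I_r|\le Cr^\gamma\delta(r)$. Summing over $r$ proves \eqref{fluxest} with $\widetilde A$ in place of $\overline A_1$.

\medskip
\noindent$\bullet$ \textit{Identifying the matrix.}
For $\ell\in\{1,1/2\}$, apply this estimate with $U=B(0,\ell)$, $u=v_{\xi,\ell}$, $G=0$ and constant $\Psi$. Since $\fint_U\nabla u=\xi$, Lemma \ref{meyers}(2) gives $|\overline A_\ell-\widetilde A|\le C\eta(1)$. Both assertions of the lemma follow.
\end{proof}

From now on, $u$ solves $(A,f,G)$ in $\Omega_R$. For $0<r\le R/2$, put
\[
K:=\|\nabla f\|_{\alpha,R}+\|G\|_{\alpha,R},\qquad D(r):=\Big(\fint_{\Omega_{2r}}|\nabla u|^2\Big)^{1/2}+K .
\]

\begin{lem}\label{approx}
Let $0<r\le R/2$. Then $|\overline A_r-\overline A_{r/2}|\le C\eta(r)$, and there is a function $\overline u$ solving $(\overline A_r,f,G)$ in $\Omega_{r/16}$ such that
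\[
\frac1r\fint_{\Omega_{r/16}}|u-\overline u|\le C\eta(r)D(r),\qquad\|\nabla\overline u\|_{\alpha,r/32}\le CD(r).
\]
\end{lem}

\begin{proof}
The field $A(x_0+r\,\cdot)$ has defect $t\mapsto\delta(rt)$. So we may assume that $x_0=0$ and $r=1$. The first assertion is then part of Lemma \ref{flux}.

Let $U=U_1$ be the domain from Section \ref{subdomains}. By the Lax--Milgram theorem there is $w\in V(U)$ with
\begin{equation}\label{weq}
\int_U\overline A_1\nabla w\cdot\nabla v=\int_U(\overline A_1-A)\nabla u\cdot\nabla v\qquad\text{for all }v\in V(U),
\end{equation}
and $\|\nabla w\|_{L^2(U)}\le CD(1)$. Put $\overline u:=u-w$. Then $\int_U\overline A_1\nabla\overline u\cdot\nabla v=\int_UA\nabla u\cdot\nabla v$ for all $v\in V(U)$, and in the Neumann case for all $v\in H^1(U;\R^m)$. By \eqref{sandwich}, $\overline u$ solves $(\overline A_1,f,G)$ in $\Omega_{1/16}$. Lemma \ref{schauder}(1) gives the bound on $\nabla\overline u$.

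Let $\|h\|_{L^\infty(U)}\le1$, and let $z$ be as in Lemma \ref{schauder}(2) with $E=\overline A_1$. By \eqref{weq},
\[
\int_Uh\cdot w=\int_U\nabla z\cdot\overline A_1\nabla w=\int_U\nabla z\cdot(\overline A_1-A)\nabla u .
\]
We have $\|\nabla z\|_{C^\alpha(U)}\le C$, and $\|\nabla u\|_{L^p(U)}\le CD(1)$ by Lemma \ref{meyers}(1). Lemma \ref{flux} bounds the right-hand side by $C\eta(1)D(1)$. Taking the supremum over $h$ gives $\|w\|_{L^1(U)}\le C\eta(1)D(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{general}}

Let $r_0$ be the power of $2$ with $R/4<r_0\le R/2$. For $k\ge0$, put
\[
r_k:=2^{-k}r_0,\qquad D_k:=D(r_k),\qquad\eta_k:=\eta(r_k),\qquad E_k:=\overline A_{r_k}.
\]
Note that $D_{k+1}\le CD_k$ and $\eta_{k+1}\le2^\gamma\eta_k$. Let $u_k$ be the function given by Lemma \ref{approx} at scale $r_k$, and put
\[
H_k:=\|\nabla u_k\|_{L^\infty(\Omega_{r_k/64})}.
\]
Then $H_0\le CD_0$.

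The difference $w=u_{k+1}-u_k$ solves $(E_{k+1},0,(E_k-E_{k+1})\nabla u_k)$ in $\Omega_{r_k/32}$. By Lemma \ref{approx} at the scales $r_k$ and $r_{k+1}$,
\[
\frac1{r_k}\fint_{\Omega_{r_k/32}}|w|+\|(E_k-E_{k+1})\nabla u_k\|_{\alpha,r_k/32}\le C\eta_kD_k .
\]
Lemma \ref{cacc} followed by Lemma \ref{schauder}(1) gives $\|\nabla w\|_{L^\infty(\Omega_{r_k/128})}\le C\eta_kD_k$. Hence $H_{k+1}\le H_k+C\eta_kD_k$, and so
\begin{equation}\label{Hk}
H_k\le CD_0+C\sum_{i<k}\eta_iD_i .
\end{equation}

Next, $u-u_k$ solves $(A,0,G-A\nabla u_k)$ in $\Omega_{r_k/64}$. Since $2r_{k+8}=r_k/128$, Lemmas \ref{cacc} and \ref{approx} give
\[
D_{k+8}\le C(\eta_kD_k+H_k+K).
\]
Combine this with \eqref{Hk}, with $K\le D_0$, and with the trivial bound $D_k\le CD_0$ for $k<8$. We obtain
\[
D_k\le CD_0+C\sum_{i<k}\eta_iD_i\qquad\text{for all }k\ge0 .
\]
By the discrete Gronwall inequality,
\begin{equation}\label{gronwall}
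D_k\le CD_0\exp\Big(C\sum_{i<k}\eta_i\Big).
\end{equation}

The theorem is trivial if $r>2r_0$. Otherwise choose $k\ge0$ with $r_k<r\le2r_k$. Then $r\le r_l\le R$ for $0\le l<k$. Using $\delta\le2/\mu$ for the terms with $l\ge k$, we get
\[
\sum_{i<k}\eta_i=\sum_{i<k}\sum_{l\ge i}2^{-\gamma(l-i)}\delta(r_l)\le C\cD_A(r,R)+C .
\]
Finally, $(\fint_{\Omega_r}|\nabla u|^2)^{1/2}\le CD_k$ and $D_0\le C(\fint_{\Omega_R}|\nabla u|^2)^{1/2}+K$. The theorem now follows from \eqref{gronwall}. \qed

\subsection{Proof of Theorem \ref{count}}

Let $J$ be a finite set of integers $j$ of the same parity with $2^j\le R$ and $\delta_A(2^j)>t$. For each $j\in J$ there is $y_j$ with $|y_j|\le2^{j+1}$ and
\begin{equation}\label{far}
|y_j-z|_A>t\qquad\text{whenever }|z|\le2^j .
\end{equation}
For $I\subset J$ put $y_I:=\sum_{j\in I}y_j$. Then $|y_I|\le8R/3$.

Let $I\ne I'$, and let $j$ be the largest index lying in exactly one of them, say in $I$. Then $y_I-y_{I'}=y_j-z$, where
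\[
|z|\le2^{j-1}+2^{j-3}+\cdots<2^j .
\]
By \eqref{far}, $|y_I-y_{I'}|_A>t$. Therefore $2^{\#J}\le\cN_A(t,3R)$. Adding the bounds for the two parities proves the first assertion. The others follow by integrating in $t$. \qed

\section{Proofs of Theorems \ref{main} and \ref{ap}}\label{proofmain}

\begin{lem}\label{global}
Let $A$ be a coefficient field.
\begin{itemize}
\item[(1)] The estimates \eqref{dir} and \eqref{neu} hold with the constant $C\exp(C\cD_A(0,1))$, where $C=C(d,m,\mu,\alpha,s,\Omega)$.
\item[(2)] The estimate \eqref{int} holds with the constant $C\exp(C\cD_A(0,\infty))$, where $C=C(d,m,\mu)$.
\end{itemize}
\end{lem}

\begin{proof}
(1) After decreasing $\alpha$, we may assume that $\alpha\le1-d/s$. Let $h$ solve $-\Delta h=F$ in $\Omega$, with $h=f$ on $\partial\Omega$ in the Dirichlet case and $\partial_\nu h=g$ in the Neumann case. In the latter case the compatibility condition holds because $u$ is a weak solution. By the Schauder estimates for the Laplacian, $\|\nabla h\|_{C^\alpha(\Omega)}$ is bounded by a constant times the norms of the data in \eqref{dir} or \eqref{neu}.

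We have $\int_\Omega(A\nabla u-\nabla h)\cdot\nabla v=0$ for all $v$ in $H^1_0(\Omega;\R^m)$, respectively in $H^1(\Omega;\R^m)$. The choice $v=u-h$ gives $\|\nabla u\|_{L^2(\Omega)}\le C\|\nabla h\|_{L^2(\Omega)}$.

Fix $R\le1$ such that $\Omega$ is $C^{1,\alpha}$ at scale $R$. For every $x_0\in\Omega$, the function $u$ solves $(A,h,\nabla h)$, respectively $(A,0,\nabla h)$, in $\Omega_R$. Apply Theorem \ref{general} at each Lebesgue point $x_0$ of $|\nabla u|^2$ and let $r\to0$.

(2) Apply Theorem \ref{general} with $\Omega=\R^d$, $\alpha=1/2$, zero data and radius $R/2$ at each Lebesgue point $x_0\in B(x,R/2)$, and let $r\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

For $t>0$, let $l(t)$ be the number of integers $l\ge0$ with $\omega(2^{-l})>t$. Then
\begin{equation}\label{lt}
\omega(2^{-l(t)})\le t\qquad\text{and}\qquad\int_0^\infty l(t)\,dt=[\omega].
\end{equation}
Divide $[-3,3]^d\times(\R^N/\Z^N)$ into $6^d2^{(d+N)l(t)}$ cubes of side $2^{-l(t)}$. If $(y,My)$ and $(y',My')$ lie in the same cube, then $|y-y'|_A\le t$. Hence
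\[
\log_2\cN_A(t,3)\le(d+N)l(t)+3d .
\]
The left-hand side vanishes for $t\ge2/\mu$. By Theorem \ref{count} and \eqref{lt},
\[
\cD_A(0,1)\le2(d+N)[\omega]+12d/\mu .
\]
This bound does not involve $M$, so the theorem follows from Lemma \ref{global}(1). \qed

\subsection{Proof of Theorem \ref{ap}}

Put $A^\e:=A(\cdot/\e)$. By Lemma \ref{global}, it suffices to bound $\cD_{A^\e}(0,\infty)$ independently of $\e$.

Under condition (i), this follows from Theorem \ref{count}, because $\cN_{A^\e}=\cN_A$.

Under condition (ii), we use $\delta_{A^\e}(r)=\delta_A(r/\e)$ and \eqref{trivial}. Since $\omega_A$ is non-decreasing and $\rho_A$ is non-increasing,
\[
\cD_{A^\e}(0,\infty)\le\sum_{2^j\le\e}\omega_A(2^j/\e)+\sum_{2^j>\e}\rho_A(2^j/\e)
\le\frac4\mu+\frac1{\log2}\Big(\int_0^1\frac{\omega_A(t)}t\,dt+\int_1^\infty\frac{\rho_A(t)}t\,dt\Big).
\]
This proves the theorem. \qed

\section{Proof of Theorem \ref{sharp}}\label{proofsharp}

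It suffices to treat $d=2$. For $d>2$ we take $A(x_1,x_2)\oplus I_{d-2}$ and the same solution.

\subsection{The construction}

\begin{lem}\label{construction}
Let $0=n_0\le n_1\le\cdots$ be even integers with $\sum_k2^{-k}n_k=\infty$. There are a symmetric, smooth, globally Lipschitz and uniformly elliptic field $A$ on $\R^2$, and a solution $u$ as in Theorem \ref{sharp}, such that for all $k\ge0$,
\begin{equation}\label{sizes}
\rho_A(2^{n_k+1})\le C2^{-k},\qquad\cN_A(C2^{-k})\le4^{n_k+k+1}.
\end{equation}
In particular, $A$ is uniformly almost periodic.
\end{lem}

\begin{proof}
Constants in this proof are absolute. Put $L_k:=2^{n_k}$ and $Q_k:=[-L_k,L_k]^2$. Define
\[
\log\lambda_k:=2^{-k-2}\log(L_k/L_{k-1}),\qquad\Lambda_k:=\lambda_1\cdots\lambda_k,\qquad\Lambda_0:=1 .
\]
Then $\Lambda_k\le L_k$. Also $\Lambda_k\to\infty$, because $\sum_{i\le k}2^{-i}(n_i-n_{i-1})\ge\frac12\sum_{i\le k}2^{-i}n_i$.

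\medskip
\noindent$\bullet$ \textit{Periodic radial stretchings.}
If $n_k=n_{k-1}$, let $T_k$ be the identity. Otherwise $L_k\ge4L_{k-1}$, so the interval $[\log(2L_{k-1}),\log L_k]$ has length at least $\max\{\log2,\frac12\log(L_k/L_{k-1})\}$. We can therefore choose a smooth function $h_k$ that equals $\log\lambda_k$ on $(-\infty,\log(2L_{k-1})]$, vanishes near $[\log L_k,\infty)$, and satisfies
\[
-2^{-k}\le h_k'\le0,\qquad|h_k''|\le C2^{-k}.
\]
Put $T_k(x):=e^{h_k(\log|x|)}x$ on $Q_k$, and extend $T_k$ so that $T_k(x)-x$ is $2L_k\Z^2$-periodic. Then $T_k$ is a smooth diffeomorphism of $\R^2$, and on $Q_k$,
\[
\nabla T_k=e^{h_k}\Big(I+h_k'\,\frac{x\otimes x}{|x|^2}\Big).
\]
So $|\nabla T_k|\le\lambda_k$ in operator norm, and $P_k:=\nabla T_k/\sqrt{\det\nabla T_k}$ satisfies
\begin{equation}\label{Pk}
|P_k-I|\le C2^{-k},\qquad|\nabla P_k|\le C2^{-k}/L_{k-1}.
\end{equation}

Let $\Phi_0$ be the identity and $\Phi_k:=T_k\circ\Phi_{k-1}$. Then $\Phi_k(x)-x$ is $2L_k\Z^2$-periodic and $|\nabla\Phi_k|\le\Lambda_k$.

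For $i\le k$, the map $T_i$ moves points only along the radii of the open discs of radius $L_i$ centred on $2L_i\Z^2$. A line containing a side of $Q_k$ either misses such a disc or passes through its centre. Hence $\Phi_k(Q_k)=Q_k$. Since $T_{k+1}(x)=\lambda_{k+1}x$ on $Q_k$, we get $\Phi_{k+1}=\lambda_{k+1}\Phi_k$ on $Q_k$. So there is a smooth map $\Phi=(u,v)$ on $\R^2$ with
\[
\Phi=\Phi_k/\Lambda_k\quad\text{on }Q_k\qquad(k\ge0).
\]

\medskip
\noindent$\bullet$ \textit{The coefficient field.}
Put $J_k:=\nabla\Phi_k/\sqrt{\det\nabla\Phi_k}$. Then $\det J_k=1$ and $J_k=(P_k\circ\Phi_{k-1})J_{k-1}$. By \eqref{Pk} and $|\nabla\Phi_{k-1}|\le L_{k-1}$,
\[
|J_k|\le C,\qquad|J_k-J_{k-1}|\le C2^{-k},\qquad|\nabla J_k|\le(1+C2^{-k})|\nabla J_{k-1}|+C2^{-k}.
\]
Thus the symmetric fields $A_k:=(J_k^TJ_k)^{-1}$ are uniformly elliptic and uniformly Lipschitz. They converge to a field $A$ with $\|A-A_k\|_\infty\le C2^{-k}$. On $Q_k$ we have
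\[
A=A_k=\det(\nabla\Phi)\,(\nabla\Phi^T\nabla\Phi)^{-1},
\]
so $A$ is smooth.

Since $A_k$ is $2L_k\Z^2$-periodic, $|y|_A\le C2^{-k}$ for $y\in2L_k\Z^2$. This gives the first bound in \eqref{sizes}. For the second, divide $\R^2/2L_k\Z^2$ into $4^{n_k+k+1}$ squares of side $2^{-k}$ and use the Lipschitz bound on $A$.

\medskip
\noindent$\bullet$ \textit{The solution.}
The formula for $A$ gives $A\nabla u=(\partial_2v,-\partial_1v)$, so $\dv(A\nabla u)=0$. On $Q_0$ we have $u(x)=x_1$. On $Q_k$ we have $|u|\le L_k/\Lambda_k$, and Caccioppoli's inequality gives
\[
\fint_{B(0,L_k/2)}|\nabla u|^2\le C\Lambda_k^{-2}\longrightarrow0 . \qedhere
\]
\end{proof}

\subsection{The choice of scales}

For the bound (i), take $n_k:=2\lfloor\Theta(2^{-k})\rfloor$ for $k\ge1$. Then $\sum_k2^{-k}n_k\ge\int_0^1\Theta(t)\,dt=\infty$, so Lemma \ref{construction} applies. If $2^{-k-1}<t\le2^{-k}$, then by \eqref{sizes},
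\[
\log\cN_A(2Ct)\le(n_k+k+1)\log4\le C'\big(\Theta(t)+\log\tfrac1t\big).
\]

For the bound (ii), put $a_j:=\min\{\varrho(2^{j+2}),1/(j+2)\}$ for $j\ge0$. We claim that $\sum_ja_j=\infty$. Otherwise $ja_j\to0$ by monotonicity, so $a_j=\varrho(2^{j+2})$ for all large $j$, contrary to the hypothesis on $\varrho$. Put
\[
\ell_k:=\#\{j\ge0:a_j\ge2^{-k}\},\qquad n_k:=2\lfloor\ell_k/2\rfloor .
\]
Then $n_0=0$ and $\sum_k2^{-k}\ell_k\ge\sum_ja_j=\infty$, so Lemma \ref{construction} applies again.

Let $2^{j+1}\le t\le2^{j+2}$ with $j\ge0$, and choose $k\ge0$ with $2^{-k-1}\le a_j<2^{-k}$. Then $n_k\le\ell_k\le j$, and so
\[
\rho_A(t)\le\rho_A(2^{n_k+1})\le2Ca_j\le2C\varrho(t).
\]
The range $1\le t\le2$ is covered by enlarging the constant. \qed

\section{Proofs of the results in Section \ref{applications}}\label{proofapp}

\begin{proof}[Proof of Corollary \ref{multi}]
Apply Theorem \ref{main} with $N=nd$ and $Mx=(x/\e_1,\dots,x/\e_n)$.
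\end{proof}

\begin{proof}[Proof of Corollary \ref{quasi}]
Let $l(t)$ be as in \eqref{lt}, and divide $\R^N/\Z^N$ into $2^{Nl(t)}$ cubes of side $2^{-l(t)}$. If $My$ and $My'$ lie in the same cube, then $|y-y'|_A\le t$. Hence $\log_2\cN_A(t)\le Nl(t)$, and Theorem \ref{count} gives
\[
\cD_A(0,\infty)\le2N[\omega].
\]
The estimate follows from Lemma \ref{global}(2).

If $u(x)=o(|x|)$, Caccioppoli's inequality shows that $\fint_{B(0,R)}|\nabla u|^2\to0$ as $R\to\infty$. Then \eqref{int} forces $\nabla u=0$.
\end{proof}

\end{document}
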